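\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\mathcal L^1}
\newcommand{\ldim}{\underline{\dim}}
\newcommand{\udim}{\overline{\dim}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dist}{dist}

\title[Distance sets and annuli for almost every norm]{Distance sets and thin annuli\\ for almost every norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for almost every norm on $\R^d$, $d\ge2$, every Borel set of Hausdorff dimension larger than $1$ has a distance set of positive Lebesgue measure. The norm is a random $C^2$ perturbation of a given curved norm, and it is chosen before the set. The threshold $1$ does not depend on $d$ and cannot be lowered for any norm, whereas the Euclidean threshold is $d/2$.

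For the same norms we obtain the optimal lower bound for the dimension of pinned distance sets, and pinned distance sets of positive measure above dimension $2$. We also show that every measure of positive lower dimension gives a vanishing share of its local mass to thin annuli. Hence return times to balls in weakly Markov systems are asymptotically exponential along all radii.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Throughout, $d\ge 2$, $|\cdot|$ is the Euclidean norm, $\Leb$ is the Lebesgue measure on $\R$ and $\dim_H$ is the Hausdorff dimension. Given a norm $N$ on $\R^d$, $B(x,r)$ is the closed ball for $N$. The lower and upper dimensions of a Borel probability measure $\mu$ are
\begin{align*}
\ldim(\mu)&=\operatorname*{ess\,inf}_x\ \liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\\
\udim(\mu)&=\operatorname*{ess\,sup}_x\ \limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
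\end{align*}
Equivalently, $\ldim(\mu)$ is the infimum of the Hausdorff dimensions of the Borel sets of positive measure.

\begin{definition}
The pinned distance sets and the distance set of $E\subset\R^d$ are
$$\Delta_x(E)=\{N(x-y):y\in E\},\qquad \Delta(E)=\bigcup_{x\in E}\Delta_x(E).$$
We write $\mu_x$ for the image of $\mu$ under $y\mapsto N(x-y)$.

Following \cite{BS}, put $A(x,r,\delta)=B(x,r)\setminus B(x,r-r^\delta)$ for $\delta>1$, and let $E_\mu(\delta,\eta)$ be the set of $x$ such that $\mu(A(x,r,\delta))\ge\eta\,\mu(B(x,r))$ for arbitrarily small $r$.
\end{definition}

These objects all measure how much mass can sit on thin annuli whose centres are typical for the same measure. Buczolich and Seuret \cite{BS} showed that this depends strongly on the norm. For every norm, $\mu(E_\mu(\delta,\eta))=0$ when $\ldim(\mu)>d-1$ and $\delta$ is large enough. For the maximum norm the restriction $\ldim(\mu)>d-1$ is necessary, while in the Euclidean plane it can be relaxed. They also drew the parallel with Falconer's distance problem, where the norm matters as well. We ask how good a norm can be in these two problems, and we show that for distance sets a typical norm is as good as possible.

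\medskip

Call \emph{threshold} of $N$ the infimum of those $s$ such that $\Leb(\Delta(E))>0$ for all Borel sets $E$ with $\dim_HE>s$. It is never less than $1$. Indeed, by prescribing long blocks of zeros in the binary expansion one gets, for each $t\in[0,1]$, a compact set $D\subset\R$ with
\begin{equation}\label{line}
\dim_HD=\dim_H(D-D)=t\quad\text{and}\quad\Leb(D-D)=0,
\end{equation}
and $D$ can be placed on a line.

Falconer \cite{Fal85} showed that the Euclidean threshold lies between $d/2$ and $(d+1)/2$. The upper bound was improved many times, notably in \cite{GIOW} and \cite{DORZ}, which also cover smooth norms with positive curvature. A proof that the Euclidean threshold equals $d/2$ was released in September 2026 by OpenAI \cite{OAI}; see also \cite{BIY,ILLLR}. At the other extreme, the threshold is $d$ for polyhedral norms \cite{Fal04} (see also \cite{KL}) and for some strictly convex ones \cite{BDN}. Hofmann and Iosevich \cite{HI} proved that a planar set of dimension larger than $1$ has a distance set of positive measure for almost every ellipse. There the set is fixed first, so nothing follows about the threshold of any one norm.

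For finite sets much more is known. Building on work of Matou\v sek \cite{Mat11}, Alon, Buci\'c and Sauermann \cite{ABS} proved that for a Baire generic norm on $\R^d$, any $n$ points determine $(1-o(1))n$ distinct distances, as many as an arithmetic progression. Our main result is a continuous counterpart of their theorem. Their argument rests on exact linear relations between unit vectors. We need estimates at every scale, and we use a probabilistic notion of typical norm.

\begin{definition}\label{defnorm}
Let $N_1$ be a norm which is $C^2$ away from $0$ and whose unit sphere has positive Gaussian curvature. Let $\varepsilon_0>0$ be small in terms of $N_1$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $k\ge2$ put
$$\rho_k=2^{-k^2},\qquad a_k=\varepsilon_0\,2^{-k}\rho_k^2,$$
and let $\Theta_k$ be a maximal set of unit vectors such that $|\theta\pm\theta'|\ge\rho_k$ whenever $\theta\ne\theta'$. For $\theta\in\Theta_k$, let $\xi_{k,\theta}$ have density $(1-|t|)_+$ and let $\zeta_{k,\theta}$ be uniform in the unit ball of $\theta^\perp$, all these random variables being independent. With $\hat z=z/|z|$, set
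$$F_k(z)=a_k\sum_{\theta\in\Theta_k}\sum_{\pm}\chi\Big(\frac{|\pm\hat z-\theta|}{\rho_k}\Big)\,\big(\xi_{k,\theta}\,\theta+\rho_k^{-1}\zeta_{k,\theta}\big)\cdot(\pm z)$$
and $N=N_1+\sum_{k\ge2}F_k$. A statement holds for \emph{almost every norm} if, for any such choice of $N_1$, $\varepsilon_0$, $\chi$ and $(\Theta_k)$, it holds almost surely for $N$.
\end{definition}

In words, on each cap of radius $\rho_k$ we add a random linear form whose size is slightly less than convexity allows. Then $N$ is a $C^2$ norm with positive curvature, at $C^2$ distance $O(\varepsilon_0)$ from $N_1$ on the unit sphere. So a property of almost every norm holds on a dense set of norms, which accumulates in particular at the Euclidean one.

\begin{theorem}\label{thsets}
For almost every norm on $\R^d$, the following holds for all nonempty Borel sets $E\subset\R^d$.
\begin{enumerate}[(i)]
\item If $\dim_HE>1$, then $\Leb(\Delta(E))>0$.
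\item One has $\sup_{x\in E}\dim_H\Delta_x(E)\ge\min\{\dim_HE,1\}$. If $\dim_HE>1$, then $\dim_H\Delta_x(E)=1$ for some $x\in E$.
\item If $\dim_HE>2$, then $\Leb(\Delta_x(E))>0$ for some $x\in E$.
\end{enumerate}
\end{theorem}

By \eqref{line}, neither (i) nor (ii) can be improved for any norm. Thus the threshold of almost every norm is exactly $1$, in every dimension. For $d\ge3$, parts (i) and (ii) fail for the Euclidean norm, and so does (iii) for $d\geq5$, because of Falconer's lattice examples. In the plane, (i) matches the Euclidean theorem, while (ii) goes beyond the Euclidean bounds for pinned distance sets that we know of; see \cite{IY}, and \cite{CS} for higher dimensions.

Theorem \ref{thsets} follows from a statement about measures.

\begin{theorem}\label{thmeas}
For almost every norm on $\R^d$, the following holds for all Borel probability measures $\mu$ which vanish on lines.
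\begin{enumerate}[(i)]
\item If $\ldim(\mu)>1$, the image of $\mu\times\mu$ under $(x,y)\mapsto N(x-y)$ is absolutely continuous.
\item For $\mu$-almost every $x$, $\ldim(\mu_x)\ge\min\{\ldim(\mu),1\}$.
\item If $\ldim(\mu)>2$, then $\mu_x$ is absolutely continuous for $\mu$-almost every $x$.
\end{enumerate}
\end{theorem}

Part (ii) says that for a typical pair $(x,y)$, the annulus of width $w$ centred at $x$ and passing through $y$ has mass at most $w^{\min\{\ldim(\mu),1\}-o(1)}$. The next theorem concerns shrinking annuli. It shows that for a typical norm the restriction $\ldim(\mu)>d-1$ of \cite[Theorem 1.3]{BS} disappears.

\begin{theorem}\label{thann}
For almost every norm on $\R^d$, every Borel probability measure with $\ldim(\mu)>0$ satisfies $\mu(E_\mu(\delta,\eta))=0$ for all $\eta\in(0,1]$ and all
$$\delta>1+4\,\frac{\udim(\mu)-\ldim(\mu)}{\ldim(\mu)}.$$
\end{theorem}

We do not claim that the constant $4$ is optimal. Our method also leaves open the following two questions.

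\begin{question}
Does Theorem \ref{thsets}(iii) hold as soon as $\dim_HE>1$? Is there a $C^\infty$ norm on $\R^d$, $d\ge3$, with threshold $1$?
\end{question}

{\bf Application to dynamical systems.}
Let $T$ preserve a probability measure $\mu$ on a Borel set $X\subset\R^d$. Pawelec, Urba\'nski and Zdunik \cite{PUZ} call this system \emph{weakly Markov} if three conditions hold: correlations decay exponentially for H\"older against $L^1$ observables; the local dimensions of $\mu$ are positive and finite almost everywhere; and for almost every $x$, the ball of radius $r$ about $x$ needs a time at least $c_x\log(1/r)$ to meet itself again. These conditions do not depend on the norm. Write $\tau_U(y)=\min\{n\ge1:T^ny\in U\}$.

\begin{theorem}\label{thdyn}
For almost every norm on $\R^d$, every weakly Markov system in $\R^d$ has the following property. For $\mu$-almost every $x$, if $U_r$ is the open ball of centre $x$ and radius $r$, the law of $\mu(U_r)\tau_{U_r}$ converges to the exponential law of mean $1$ as $r\to0$, both under $\mu$ and under $\mu(\,\cdot\mid U_r)$.
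\end{theorem}

For non-conformal systems, this convergence is obtained in \cite{PUZ} along a large set of radii, and in \cite[Theorem 1.10]{BS} along all radii under a lower bound on $\ldim(\mu)$.

\medskip

Let us describe the proof of Theorem \ref{thmeas}. At precision $\rho^2$, the norm has one independent parameter for each cap of radius $\rho$. By the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}, a measure of dimension $s$ which vanishes on lines sees about $\rho^{-\min\{s,1\}}$ caps or more. There are far too many measures for a union bound. However, an excess of coincidences between distances is already visible on a random sample which has fewer points than there are caps, and such samples can be enumerated. The argument breaks down when the coincidences involve few caps. We then delete the pairs $(x,y)$ responsible for this. The deleted sets have small measure and short descriptions, so they can be included in the union bound at the next scale.

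The theorem of \cite{OSW} is the only deep result that we use, and we do not rely on \cite{OAI}. Several ideas come from elsewhere. Discarding heavy tubes is central in \cite{KS,GIOW}. The treatment of nearby points adapts Kaufman's energy argument \cite{Kau}. Sampling to reduce entropy is Maurey's empirical method, and comparing the entropy of test objects with the randomness available is in the spirit of \cite{Bou}. Our conditional densities resemble the martingales of \cite{SS}. Counting families of events with disjoint supports is a device found in \cite{Jan}.

Section \ref{secprel} contains the probabilistic part of the argument. Theorem \ref{thmeas} is proved in Section \ref{secmeas}, and Theorem \ref{thsets} is deduced from it in Section \ref{secsets}. Section \ref{secann}, which is independent of Sections \ref{secmeas} and \ref{secsets}, contains the proofs of Theorems \ref{thann} and \ref{thdyn}.

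\section{The random norm and a transference principle}\label{secprel}

\subsection{Preliminaries}

The positive constants $C,c$ may change from line to line. They may depend on the data of Definition \ref{defnorm} and on the exponents and measures under consideration, but never on $k$. When $k$ is fixed we write $\rho=\rho_k$, and $u\la v$ means $u\le e^{Ck}v$. Thus $\rho_{k-1}\la\rho_{k+1}$ and $\rho^2\la a_{k+1}$, while $e^{Ck}\le\rho^{-c}$ for large $k$.

The pairs $(\xi_{k,\theta},\zeta_{k,\theta})$, $\theta\in\Theta_k$, are the \emph{variables of generation $k$}. We write $\E_k$ and $\PP_k$ for integration with respect to these variables only, and $N_k=N_1+F_2+\dots+F_k$. For $z\neq0$ let
$$\Theta_k(z)=\{\theta\in\Theta_k:\min_\pm|\pm\hat z-\theta|\le3\rho_k\},$$
and let $\Theta_k(0)=\emptyset$. This set has at most $C$ elements, and $F_k(z)$, $\nabla F_k(z)$ depend only on the variables that it indexes. By maximality, some $\theta\in\Theta_k$ is within $\rho_k$ of $\hat z$ or $-\hat z$. We call it \emph{central} for $z$. Its cut-off equals $1$ at all $z'$ with $|\hat z'-\hat z|\le\rho_k$.

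Let $\mathcal Z=\{1/2\le|z|\le3\}$. For $z\in\mathcal Z$ and $\theta\in\Theta_k(z)$ one has $|\zeta_{k,\theta}\cdot z|\le C\rho_k$. Hence $|\nabla^jF_k|\le Ca_k\rho_k^{-j}$ on $\mathcal Z$ for $j=0,1,2$. So for small $\varepsilon_0$, and for all values of the variables, $N$ and the $N_k$ are norms with positive curvature, uniformly bounded in $C^2(\mathcal Z)$ and uniformly bounded below on $\mathcal Z$. Moreover
\begin{equation}\label{tail}
|N-N_k|\le Ca_{k+1},\qquad|\nabla N-\nabla N_k|\le Ca_{k+1}/\rho_{k+1}\qquad\text{on }\mathcal Z.
\end{equation}

For $z\in\mathcal Z$, let $p_k(z,\cdot)$ be the density of $N(z)$ conditioned on the generations up to $k$. It is the density of $N(z)-N_k(z)$, translated by $N_k(z)$.

\begin{lemma}\label{lemdens}
Let $z,z'\in\mathcal Z$ and let $k$ be large.
\begin{enumerate}[(a)]
\item $p_k(z,t)\le C/a_{k+1}$, and $p_k(z,t)=0$ unless $|t-N_k(z)|\le Ca_{k+1}$.
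\item If $|z-z'|\le\rho_{k+1}/10$, then $|p_k(z,t)-p_k(z',t)|\le Ca_{k+1}^{-2}|z-z'|$.
\item $\E_kp_k(z,t)=p_{k-1}(z,t)$.
\item If $1/2\le|v|\le2$ and $0<\tau\le\rho_k$, then $\PP_k(|\nabla N_k(z)\cdot v|\le\tau)\le C\tau\rho_k/a_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in\Theta_{k+1}$ be central for $z$. Within distance $\rho_{k+1}/10$ of $z$ we have $N=R+h\,\xi_{k+1,\theta}$, where $h(z)=a_{k+1}|\theta\cdot z|$, and $R$ is $C$-Lipschitz and independent of $\xi_{k+1,\theta}$. So $p_k(z,t)$ is an average of the quantities $h(z)^{-2}(h(z)-|t-R(z)|)_+$. With \eqref{tail}, this gives (a) and (b). Part (c) holds because the law of $N(z)-N_{k-1}(z)$ is the convolution of those of $F_k(z)$ and $N(z)-N_k(z)$.

For (d), let $\theta\in\Theta_k$ be central for $z$. Since $\nabla N_k(z)\cdot\hat z=N_k(\hat z)\ge c$, the event is empty if $v$ makes a small enough angle with $\pm\theta$. Otherwise $\zeta_{k,\theta}\cdot v$ has a bounded density, and $\nabla N_k(z)\cdot v$ is the sum of $\pm a_k\rho_k^{-1}\zeta_{k,\theta}\cdot v$ and a term independent of $\zeta_{k,\theta}$.
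\end{proof}

\subsection{From finite samples to all measures}\label{sectransfer}

Fix $b>0$ and an integer $l\ge2$, and put $n=\lceil\rho_{k-1}^{-b}\rceil$. Suppose that for each large $k$ we are given the following non-random data:
\begin{itemize}
\item a finite set $\Omega_k$ with $\log\#\Omega_k\le Ck^2$;
\item for each $\omega\in\Omega_k^l$, a set $\Theta(\omega)\subset\Theta_k$ with at most $C$ elements;
\item a family of at most $\exp(Ck^2n)$ \emph{kernels} $\Phi:\Omega_k^l\to[0,\rho_k^{-3}]$, where each value $\Phi(\omega)$ is a Borel function of the variables of generations less than $k$ and of the variables of generation $k$ indexed by $\Theta(\omega)$.
\end{itemize}

Consider probability spaces $(M_j,\lambda_j)$, $1\le j\le l$, with measurable maps $M_j\to\Omega_k$. Through these maps, $\Phi$, $\E_k\Phi$ and $\Theta$ become functions on $M=\prod M_j$, which we equip with $\lambda=\prod\lambda_j$. For a function $\Psi\ge0$ on $M$ and $J\subset\{1,\dots,l\}$, let $\Psi_J$ be the integral of $\Psi$ over the coordinates outside $J$. Put
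$$\Psi^\theta=\Psi\,\one_{\{\theta\in\Theta\}},\qquad V_J(\Psi)=\sum_{\theta\in\Theta_k}\int(\Psi^\theta_J)^2\,d\lambda.$$
Since each $\Theta(\omega)$ has at most $C$ elements,
\begin{equation}\label{supbound}
V_J(\Psi)\le C\,\max_\theta\,\sup\Psi_J^\theta\,\int\Psi\,d\lambda.
\end{equation}

\begin{proposition}\label{proptransfer}
Almost surely there is $k_1$ with the following property. For every $k\ge k_1$, every kernel $\Phi$ of the family, all spaces and maps as above, and every measurable $\Psi$ with $0\le\Psi\le\Phi$, there is $H\subset\Theta_k$ with $\#H\le\rho_k^{-b}$ such that
$$\int_{\{\Theta\cap H=\emptyset\}}\Psi\,d\lambda\le(1+3k^{-2})\int\E_k\Phi\,d\lambda+\rho_k^3+k^3\Big(\sum_{J\ne\emptyset}n^{1-\#J}V_J(\Psi)\Big)^{1/2}.$$
\end{proposition}

The point is that the kernel, the measures, the maps and $\Psi$ may all be chosen after the norm.

\begin{proof}
{\bf Step 1: samples.} A \emph{sample} consists of $l$ lists of $n$ points of $\Omega_k$. Taking one entry from each list produces $n^l$ tuples, and $\langle\,\cdot\,\rangle$ denotes the average over these tuples. Let $q=k^5n$ and
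$$\Sigma=n^{-lq}\sum\Phi(\omega_1)\cdots\Phi(\omega_q),$$
where the sum runs over the sequences of $q$ tuples of the sample for which the sets $\Theta(\omega_i)$ are pairwise disjoint. By independence, $\E_k\Sigma\le\langle\E_k\Phi\rangle^q$. By Markov's inequality, the bound
\begin{equation}\label{markov}
\Sigma\le e^{q/k^2}\langle\E_k\Phi\rangle^q
\end{equation}
fails with probability at most $e^{-k^3n}$. There are at most $e^{Ck^2n}$ choices of the sample and of $\Phi$. By the Borel--Cantelli lemma, almost surely \eqref{markov} holds for all large $k$, all samples and all kernels. The rest of the proof is deterministic.

Choosing $\omega_1,\dots,\omega_q$ one after the other, we see that
$$\Sigma\ge\Big(\min_{\#H'\le Cq}\langle\Phi\,\one_{\{\Theta\cap H'=\emptyset\}}\rangle\Big)^q.$$
So for each sample there is a set $H'$ of at most $Cq$ indices such that
\begin{equation}\label{cover}
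\langle\Phi\,\one_{\{\Theta\cap H'=\emptyset\}}\rangle\le e^{1/k^2}\langle\E_k\Phi\rangle.
\end{equation}

\smallskip
{\bf Step 2: measures.} Draw $n$ independent points from each $\lambda_j$, and apply \eqref{cover} to their images in $\Omega_k$. By the Cauchy--Schwarz inequality,
$$\langle\Psi\rangle\le e^{1/k^2}\langle\E_k\Phi\rangle+\sum_{\theta\in H'}\langle\Psi^\theta\rangle\le e^{1/k^2}\langle\E_k\Phi\rangle+\Big(Cq\sum_{\theta}\langle\Psi^\theta\rangle^2\Big)^{1/2}.$$
Among the pairs of tuples, those which use the same entry exactly in the lists $j\in J$ form a proportion at most $n^{-\#J}$. For such a pair, the product of the two values of $\Psi^\theta$ has mean $\int(\Psi_J^\theta)^2d\lambda$. Averaging over the sample therefore gives
\begin{equation}\label{averaged}
\int\Psi\,d\lambda\le e^{1/k^2}\int\E_k\Phi\,d\lambda+\Big(Cq\sum_Jn^{-\#J}V_J(\Psi)\Big)^{1/2},
\end{equation}
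where now $J=\emptyset$ is included.

\smallskip
{\bf Step 3: heavy caps.} Start with $H=\emptyset$ and write $\widetilde\Psi=\Psi\one_{\{\Theta\cap H=\emptyset\}}$. As long as $\int\widetilde\Psi>\rho^3$ and some $\theta$ satisfies $\int\widetilde\Psi^\theta>(k^5q)^{-1}\int\widetilde\Psi$, add this $\theta$ to $H$. Each step multiplies $\int\widetilde\Psi$ by at most $1-(k^5q)^{-1}$, and initially $\int\widetilde\Psi\le\rho^{-3}$. So the process stops after at most $Ck^{12}n$ steps. This is less than $\rho_k^{-b}$ for large $k$, since $\rho_{k-1}/\rho_k=2^{2k-1}$.

If it stops with $\int\widetilde\Psi\le\rho^3$, we are done. Otherwise \eqref{supbound} gives $CqV_\emptyset(\widetilde\Psi)\le Ck^{-5}(\int\widetilde\Psi)^2$. We apply \eqref{averaged} to $\widetilde\Psi$, move the term $J=\emptyset$ to the left-hand side, and use $V_J(\widetilde\Psi)\le V_J(\Psi)$ for the other terms.
\end{proof}

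\section{Proof of Theorem \ref{thmeas}}\label{secmeas}

\subsection{Reduction to two separated measures}

Let $\mu,\nu$ be probability measures with supports $X,Y\subset\{|x|\le2\}$. We call $(\mu,\nu)$ an \emph{$s$-pair} if $X$ and $Y$ have Euclidean diameter at most $1/10$, if $1\le|x-y|\le2$ on $X\times Y$, and if
\begin{equation}\label{frost}
\sup_x\int|x-x'|^{-s}d\mu(x')+\sup_y\int|y-y'|^{-s}d\nu(y')<\infty.
\end{equation}
Adapting the terminology of \cite{OSW}, we say that it has \emph{$\sigma$-thin tubes} if for each $\epsilon>0$ there are $C_\epsilon$ and a Borel set $\Gamma\subset X\times Y$ with $(\mu\times\nu)(\Gamma)\ge1-\epsilon$ such that, for all lines $\ell$ and all $r>0$,
\begin{equation}\label{thin}
\begin{aligned}
\nu\{y:(x,y)\in\Gamma,\ \dist(y,\ell)\le r\}&\le C_\epsilon r^\sigma&&\text{for }x\in\ell,\\
\mu\{x:(x,y)\in\Gamma,\ \dist(x,\ell)\le r\}&\le C_\epsilon r^\sigma&&\text{for }y\in\ell.
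\end{aligned}
\end{equation}

\begin{lemma}\label{lemthin}
An $s$-pair with $s>1$ has $(s-1)$-thin tubes. An $s$-pair whose measures vanish on lines has $\sigma$-thin tubes for every $\sigma\in(0,\min\{s,1\})$.
\end{lemma}

\begin{proof}
The first claim follows by covering a tube with $C/r$ balls of radius $r$.

For the second we use \cite[Corollary 2.18]{OSW}, numbered as in the arXiv version, which reads as follows. Let $0<\sigma<t\le1$ and $C_1,\epsilon>0$. There is $\tau>0$ such that \eqref{thin} holds, on a set of measure at least $1-\epsilon$ and with some constant $C_\epsilon$, for any two probability measures on the unit disc with these properties: their supports are $1/C_1$-separated, they give mass at most $C_1r^t$ to all discs of radius $r$, and for some $r_0>0$ they give mass at most $\tau$ to all tubes of width $r_0$. By compactness, the last condition holds for measures which vanish on lines.

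Take $\sigma<t<\min\{s,1\}$. For an open set of $2$-planes, the orthogonal projections of $X$ and $Y$ are disjoint. For almost every plane, the projections of $\mu$ and $\nu$ have finite $t$-energy \cite[Chapter 9]{Mat95}. For almost every plane they also vanish on lines. Indeed, almost every triple of points is non-collinear, so by Fubini's theorem the same is true in almost every projection. Fix a plane with these three properties. Restrict the projected measures to compact sets of measure close to $1$ on which they satisfy a Frostman condition of exponent $t$, rescale, apply the quoted result, and pull back $\Gamma$. Since a tube through $x$ projects into a tube through the projection of $x$, this gives \eqref{thin}.
\end{proof}

\begin{proposition}\label{propmain}
Almost surely, the following holds for all $s$-pairs $(\mu,\nu)$.
\begin{enumerate}[(i)]
\item If $s>1$ and the pair has $\sigma$-thin tubes for all $\sigma<1$, the image of $\mu\times\nu$ under $(x,y)\mapsto N(x-y)$ is absolutely continuous.
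\item If the pair has $\sigma$-thin tubes and $0<\beta<\min\{s,\sigma,1\}$, then $\ldim(\nu_x)\ge\beta$ for $\mu$-almost every $x$.
\item If $s>1$ and the pair has $\sigma$-thin tubes for some $\sigma>1$, then $\nu_x$ is absolutely continuous for $\mu$-almost every $x$.
\end{enumerate}
\end{proposition}

This implies Theorem \ref{thmeas}. Indeed, let $\mu$ vanish on lines and let $0<s<s'<\ldim(\mu)$. Up to a null set, $\R^d$ is a countable union of compact sets, on each of which the restriction of $\mu$ gives mass $O(r^{s'})$ to balls of radius $r$. Hence $\mu\times\mu$ is carried by countably many products $X\times Y$ for which the normalized restrictions of $\mu$ form an $s$-pair, after a translation and a dilation. Apply Lemma \ref{lemthin} and Proposition \ref{propmain} to each of them, and let $s$ tend to $\ldim(\mu)$.

\medskip

We prove the three parts of Proposition \ref{propmain} together. Choose exponents $\alpha,\beta,\gamma>0$ and a rational number $b$ with
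\begin{equation}\label{exps}
\alpha<\min\{1,s,b\},\qquad \beta\le1,\qquad\beta+2\gamma<b<\sigma,\qquad2\beta+2\gamma<s+\alpha.
\end{equation}
In case (ii), take $\beta<\alpha<b<\min\{s,\sigma,1\}$ and $\gamma$ small. In case (iii), take $\beta=1$, $\alpha$ close to $1$, $1<b<\sigma$ and $\gamma$ small. In case (i), take $\beta<\alpha<b<\sigma<1$ and $\gamma$ small, in such a way that moreover
\begin{equation}\label{exps2}
\gamma_1:=2-2\beta+\gamma<\min\Big\{\frac{s-1}3,\frac1{10}\Big\}.
\end{equation}

\subsection{Deletions and simple sets}

Let $[x]_k$ be the centre of the half-open dyadic cube of side $\rho_k^{10}$ containing $x$. For a pair $u=(x,y)$ with $|x|,|y|\le2$, put
$$z_k(u)=[x]_k-[y]_k,\qquad\Theta_k(u)=\Theta_k(z_k(u)),\qquad t_k(u)=N_k(z_k(u)).$$
Let $\mathcal I_k$ be the family of intervals $[i\rho_k^2,(i+2)\rho_k^2)$, $i\in\mathbb Z$, which meet $[0,C]$, where $C$ is a non-random bound for all the $t_k(u)$. Each possible value of $t_k$ lies in two of these intervals, and two values at distance at most $\rho_k^2$ lie in a common one.

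\begin{definition}
A \emph{deletion of generation $k$} removes one of the following sets of pairs.
\begin{enumerate}
\item[(D1)] $\{u:\Theta_k(u)\cap H\ne\emptyset\}$, where $H\subset\Theta_k$ and $\#H\le\rho_k^{-b}$.
\item[(D2)] $\{(x,y):\Theta_k(x,y)\cap\Theta_k(x,y^*)\ne\emptyset\text{ for some }y^*\in Y^*\}$, where $\#Y^*\le\rho_k^{-b}$; or the same set with the roles of $x$ and $y$ exchanged.
\item[(D3)] $\{u:t_k(u)\in\bigcup_{I\in\mathcal I'}I\}$, where $\mathcal I'\subset\mathcal I_k$ and $\#\mathcal I'\le\rho_k^{-b}$.
\end{enumerate}
A set is \emph{$k$-simple} if it is obtained from a product $X'\times Y'$ of Borel sets by at most eight deletions of each generation $j\le k$.
\end{definition}

In (D2) only the points $[y^*]_k$ matter. So the deletions defining a $k$-simple set can be specified in at most $\exp(Ck^2\rho_k^{-b})$ ways. Once they are specified, whether they remove $u=(x,y)$ depends only on $[x]_k$, $[y]_k$ and the variables of generations at most $k$.

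For fixed $x$, the points $y\in Y$ with $\theta\in\Theta_k(x,y)$ lie within $C\rho_k$ of the line $x+\R\theta$, and likewise for fixed $y$. By \eqref{thin},
\begin{equation}\label{cost}
\text{(D1) or (D2) removes from $\Gamma$ a set of measure at most } CC_\epsilon\rho_k^{\sigma-b}.
\end{equation}

\subsection{Three energies}

From now on $k$ is large, so that $z_k(u)\in\mathcal Z$ for $u\in X\times Y$. Let $G\subset X\times Y$ be a Borel set. Put
$$K_k(u,u')=\int p_k(z_k(u),t)\,p_k(z_k(u'),t)\,dt\le\rho_k^{-3},$$
and define the pinned and unpinned energies by
\begin{align*}
P_k(G)&=\iiint\one_G(x,y)\one_G(x,y')K_k\big((x,y),(x,y')\big)\,d\mu(x)d\nu(y)d\nu(y'),\\
U_k(G)&=\iint_{G\times G}K_k(u,u')\,d(\mu\times\nu)(u)\,d(\mu\times\nu)(u').
\end{align*}

The third energy controls nearby points. Let $\pi$ be the image of the measure $|y-y'|^{-s}d\nu(y)d\nu(y')$ under $(y,y')\mapsto(y,(y-y')/|y-y'|)$, normalized to be a probability. By \eqref{frost}, its first marginal is at most $C\nu$. Let $\tau_k=C_0a_{k+1}/\rho_{k+1}$. By \eqref{tail}, we can choose $C_0$ independently of $\mu,\nu$ so that
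\begin{equation}\label{grad}
|\nabla N_k(z_k(u))\cdot[v]_k-\nabla N(x-y)\cdot v|\le\tau_k/4
\end{equation}
for all $u=(x,y)\in X\times Y$, all unit vectors $v$ and all values of the variables. Put
$$S_k(G)=(\mu\times\pi)\big\{(x,(y,v)):(x,y)\in G,\ |\nabla N_k(z_k(x,y))\cdot[v]_k|\le\tau_k\big\}.$$

We also need the masses of thin annuli. For $I\in\mathcal I_k$, let
$$m_x(I)=\nu\{y:(x,y)\in G,\ t_k(x,y)\in I\},$$
and let $m_x^\theta(I)$ be defined in the same way with the extra condition $\theta\in\Theta_k(x,y)$. We view $m_x$ and $m_x^\theta$ as vectors of $\ell^2(\mathcal I_k)$, and we put
$$L_k(G)=\int\sum_{\theta\in\Theta_k}\|m_x^\theta\|^2\,d\mu(x).$$

All these quantities can only decrease when $G$ shrinks. The definitions of $t_k$, $\Theta_k$ and of simple sets are symmetric in $x$ and $y$. A star indicates that $\mu$ and $\nu$ are exchanged, as in $P_k^*$, $S_k^*$, $L_k^*$, $m_y^*$. Every statement below has a starred version with the same proof.

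\begin{lemma}\label{lemcompare}
For large $k$, and $u,u'\in X\times Y$:
\begin{enumerate}[(a)]
\item $K_k(u,u')\la\rho^{-2}\sum_{I\in\mathcal I_k}\one_I(t_k(u))\one_I(t_k(u'))$;
\item $\int\|m_x\|^2d\mu(x)\le C\rho^2\min\{P_{k-1}(G),P_k(G)\}$;
\item if $\Theta_k(u)\cap\Theta_k(u')=\emptyset$, then $\E_kK_k(u,u')\le K_{k-1}(u,u')+\rho^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $a_k=o(\rho_k^2)$. By \eqref{tail} and Lemma \ref{lemdens}(a), for $j=k-1$ and $j=k$ the density $p_j(z_j(u),\cdot)$ is supported within $\rho^2/2$ of $t_k(u)$. With Lemma \ref{lemdens}(a), this gives (a). It also shows that $m_x(I)$ is at most the integral of
\begin{equation}\label{fjx}
f_{j,x}=\int\one_G(x,y)\,p_j(z_j(x,y),\cdot)\,d\nu(y)
\end{equation}
over the $\rho^2$-neighbourhood of $I$. Since $P_j(G)=\int\|f_{j,x}\|_2^2\,d\mu(x)$, part (b) follows from the Cauchy--Schwarz inequality.

In (c), independence and Lemma \ref{lemdens}(c) give
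$$\E_kK_k(u,u')=\int p_{k-1}(z_k(u),t)\,p_{k-1}(z_k(u'),t)\,dt.$$
By Lemma \ref{lemdens}(b), replacing $z_k$ with $z_{k-1}$ changes this integral by at most $Ca_k^{-2}\rho_{k-1}^{10}\le\rho^3$.
\end{proof}

We apply Proposition \ref{proptransfer} to the following kernels, where $G_{k-1}$ is any $(k-1)$-simple set. The \emph{slab kernel} is a function of the two variables $x$ and $(y,v)$:
$$\Phi=\one_{G_{k-1}}(x,y)\,\one_{\{|\nabla N_k(z_k(x,y))\cdot[v]_k|\le\tau_k\}},\qquad\Theta=\Theta_k(x,y).$$
The \emph{distance kernel} is
$$\Phi=\one_{G_{k-1}}(u)\one_{G_{k-1}}(u')\one_{\{\Theta_k(u)\cap\Theta_k(u')=\emptyset\}}K_k(u,u'),\qquad\Theta=\Theta_k(u)\cup\Theta_k(u').$$
It is regarded either as a function of the four variables $x,y,x',y'$, or, with $x'=x$, as a function of the three variables $x,y,y'$. All kernels are set to zero when a vector $z_k$ falls outside $\mathcal Z$.

These kernels fit the setting of Section \ref{sectransfer}. The set $\Omega_k$ consists of the possible values of $[x]_k$ or of $([y]_k,[v]_k)$, together with one extra symbol on which the kernels vanish and $\Theta$ is empty. The points outside the factors $X'$, $Y'$ of $G_{k-1}$ are sent to this symbol. Hence only the deletions have to be counted, and there are at most $\exp(Ck^2n)$ kernels. These families do not depend on $\mu$ and $\nu$. \emph{From now on we fix a norm for which the conclusion of Proposition \ref{proptransfer} holds for these families and all rational $b$.}

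\subsection{The induction step}\label{secstep}

Let $k_0$ be large. Suppose that $k>k_0$, that $\Lambda\ge\rho_{k_0}^{-3}$, and that $G_{k-1}\subset X\times Y$ is a $(k-1)$-simple set satisfying
\begin{equation}\label{hyp}
\begin{aligned}
S_j(G_{k-1}),\ S_j^*(G_{k-1})&\le\Lambda\rho_j^\alpha&&\text{for }k_0\le j\le k-1,\\
P_{k-1}(G_{k-1}),\ P^*_{k-1}(G_{k-1})&\le\Lambda\rho_{k-1}^{2\beta-2},\\
U_{k-1}(G_{k-1})&\le\Lambda&&\text{in case (i).}
\end{aligned}
\end{equation}
We shrink $G_{k-1}$ in several stages, always calling $G$ the current set. Each bound obtained at one stage remains true at the later ones. The constants do not depend on $k_0$ or $\Lambda$, and the required size of $k_0$ does not depend on $\Lambda$.

\subsubsection{Removing heavy tubes}

\begin{lemma}\label{lemtubes}
After two deletions of type {\rm(D2)}, for all $\theta\in\Theta_k$, $x\in X$, $y\in Y$,
\begin{equation}\label{tubes}
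\begin{aligned}
\nu\{y':(x,y')\in G,\ \theta\in\Theta_k(x,y')\}&\la\rho^b,\\
\mu\{x':(x',y)\in G,\ \theta\in\Theta_k(x',y)\}&\la\rho^b.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
This is the $\varepsilon$-net argument of \cite{HW}. As $x$ and $\theta$ vary, there are at most $e^{Ck^2}$ sets $\{y':\theta\in\Theta_k(x,y')\}$. Let $Y^*$ consist of $\lfloor\rho^{-b}\rfloor$ independent points of law $\nu$. With positive probability, $Y^*$ meets each of these sets whose mass exceeds $k^3/\lfloor\rho^{-b}\rfloor$. Apply (D2) with such a $Y^*$. If $(x,y')$ survives and $\theta\in\Theta_k(x,y')$, the set associated with $x$ and $\theta$ misses $Y^*$, so its mass is $\la\rho^b$. The second bound is symmetric.
\end{proof}

\subsubsection{Slabs, and pairs in the same cap}

\begin{lemma}\label{lemslab}
After one deletion of type {\rm(D1)}, $S_k(G)\le\Lambda\rho^\alpha$.
\end{lemma}

\begin{proof}
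Let $\Phi$ be the slab kernel of $G_{k-1}$ and let $\Psi=\Phi\one_G(x,y)$. By \eqref{grad}, whatever the variables of generation $k$, the inequality defining $S_k$ implies the one defining $S_{k-1}$. Hence $\int\Psi\le\Lambda\rho_{k-1}^\alpha$, and Lemma \ref{lemdens}(d) gives
$$\int\E_k\Phi\le C\frac{\tau_k\rho_k}{a_k}S_{k-1}(G_{k-1})\le C4^{-k}\Lambda\rho_{k-1}^\alpha\le C4^{-(1-\alpha)k}\Lambda\rho^\alpha.$$
If $\#J=1$, then $\Psi_J^\theta\la\rho^b$ by \eqref{tubes}, since the first marginal of $\pi$ is at most $C\nu$. If $\#J=2$, then $n^{-1}\Psi^\theta_J\la\rho^b$. By \eqref{supbound}, $\sum_{J\neq\emptyset}n^{1-\#J}V_J(\Psi)\la\Lambda\rho^{b+\alpha}$. After deleting the set $H$ of Proposition \ref{proptransfer},
$$S_k(G)\le C4^{-(1-\alpha)k}\Lambda\rho^\alpha+\rho^3+e^{Ck}\Lambda\rho^{(b+\alpha)/2}\le\Lambda\rho^\alpha,$$
because $\alpha<\min\{1,b\}$.
\end{proof}

\begin{lemma}\label{lemclose}
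One has $L_k(G)\la\Lambda\rho^{s+\alpha}$.
\end{lemma}

\begin{proof}
We first show that for every $\tau\ge\rho$,
\begin{equation}\label{allslabs}
(\mu\times\pi)\{(x,(y,v)):(x,y)\in G,\ |\nabla N(x-y)\cdot v|\le\tau\}\la\Lambda\tau^\alpha.
\end{equation}
Let $j\ge k_0$ be the least integer with $\tau_j<2\tau$. Then $j\le k$, as $\tau_k<\rho_k$, and $\rho_{j-1}\la\tau_j<2\tau$. If $j=k_0$, then $1\le\Lambda\rho_{k_0}^\alpha\la\Lambda\tau^\alpha$ and there is nothing to prove. Otherwise $\tau\le\tau_{j-1}/2$. By \eqref{grad}, the left-hand side is then at most $S_{j-1}(G)\le\Lambda\rho_{j-1}^\alpha$, and \eqref{allslabs} follows.

Up to a constant, $L_k(G)$ is at most the $\mu\times\nu\times\nu$ measure of the triples $(x,y,y')$ such that $(x,y)\in G$, the sets $\Theta_k(x,y)$ and $\Theta_k(x,y')$ meet, and $|N(x-y)-N(x-y')|\le C\rho^2$. For such a triple, the directions of $x-y$ and $x-y'$ differ by at most $C\rho$. (They cannot be nearly opposite, since $Y$ has small diameter.) From $z=N(z)\hat z/N(\hat z)$ we deduce that $|y-y'|\le C\rho$. By Taylor's formula,
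$$|\nabla N(x-y)\cdot(y-y')|\le C\rho^2.$$
Let $h\in[\rho^2,C\rho]$ be dyadic. By the definition of $\pi$ and by \eqref{allslabs} with $\tau=C\rho^2/h$, the triples with $h/2<|y-y'|\le h$ have measure
$$\la h^s\Lambda(\rho^2/h)^\alpha\le C\Lambda\rho^{s+\alpha},$$
because $s>\alpha$. There are $O(k^2)$ values of $h$. The triples with $|y-y'|\le\rho^2$ have measure at most $C\rho^{2s}\le C\rho^{s+\alpha}$.
\end{proof}

\subsubsection{Pairs in different caps}

We now treat $P_k$ and $U_k$ together. Let $\mathcal E_k$ be either of them. Accordingly the variables are $x,y,y'$, with $u=(x,y)$ and $u'=(x,y')$, or they are $x,y,x',y'$, with $u=(x,y)$ and $u'=(x',y')$. Put
$$W=\one_G(u)\one_G(u')\sum_{I\in\mathcal I_k}\one_I(t_k(u))\one_I(t_k(u'))\le2,\qquad W^\theta=W\one_{\{\theta\in\Theta_k(u)\}}.$$
For a nonempty set $J$ of variables, let
$$Q_J=\rho^{b(\#J-1)}\sum_{\theta\in\Theta_k}\int(W_J^\theta)^2.$$
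As in \eqref{supbound},
\begin{equation}\label{supbound2}
Q_J\le C\rho^{b(\#J-1)}\,\max_\theta\,\sup W_J^\theta\,\int W.
\end{equation}

\begin{lemma}\label{lemfar}
One deletion of type {\rm(D1)} turns $G$ into a set $G'$ with
$$\mathcal E_k(G')\le(1+3k^{-2})\,\mathcal E_{k-1}(G_{k-1})+C\rho^3+e^{Ck}\rho^{-2}\Big(L_k(G)+\max_JQ_J^{1/2}\Big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lemcompare}(a), the pairs for which $\Theta_k(u)$ meets $\Theta_k(u')$ contribute $\la\rho^{-2}L_k(G)$ to $\mathcal E_k(G')$. For $U_k$ this also uses the inequality $\|\int m_x^\theta\,d\mu\|^2\le\int\|m_x^\theta\|^2d\mu$.

For the other pairs, let $\Phi$ be the distance kernel of $G_{k-1}$, and apply Proposition \ref{proptransfer} to $\Psi=\Phi\one_G(u)\one_G(u')$. By Lemma \ref{lemcompare}(c), $\int\E_k\Phi\le\mathcal E_{k-1}(G_{k-1})+\rho^3$. By Lemma \ref{lemcompare}(a), $\Psi^\theta\la\rho^{-2}(W^\theta+\widetilde W^\theta)$, where $\widetilde W^\theta$ is $W^\theta$ with $u$ and $u'$ exchanged. Hence $\sum_{J\ne\emptyset}n^{1-\#J}V_J(\Psi)\la\rho^{-4}\max_JQ_J$. After deleting the resulting set $H$, all $u,u'\in G'$ satisfy $\Theta\cap H=\emptyset$.
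\end{proof}

\begin{lemma}\label{lempinned}
After removing from $X$ and $Y$ sets of measure at most $C\rho^\gamma$, and after one deletion of type {\rm(D1)}, one has
\begin{equation}\label{mx}
\|m_x\|^2\le\Lambda\rho^{2\beta-\gamma}\quad\text{for all }x,
\end{equation}
and $P_k(G)\le(1+4k^{-2})\Lambda\rho^{2\beta-2}$.
\end{lemma}

\begin{proof}
Here the variables are $x,y,y'$. By Lemma \ref{lemcompare}(b) and \eqref{hyp},
$$\int W=\int\|m_x\|^2d\mu\le C\Lambda\rho^{2\beta}.$$
Remove from $X$ the points $x$ where $W_{\{x\}}=\|m_x\|^2$ exceeds $\Lambda\rho^{2\beta-\gamma}$. Remove from $Y$ the points $y'$ where $W_{\{y'\}}$ exceeds the same number. These sets have measure at most $C\rho^\gamma$. For the new set $G$, both marginals are at most $\Lambda\rho^{2\beta-\gamma}$ everywhere. In particular \eqref{mx} holds, and $m_x(I)\le\Lambda\rho^{\beta-\gamma/2}$. We claim that
\begin{equation}\label{Qpinned}
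Q_J\la\Lambda^2\rho^{4\beta+\gamma}\quad\text{for every }J.
\end{equation}

\smallskip
{\bf $\bullet$ Case $J=\{x\}$.} Here $W_J^\theta$ is the scalar product of $m_x^\theta$ and $m_x$. So $Q_J\le\Lambda\rho^{2\beta-\gamma}L_k(G)$, and \eqref{Qpinned} follows from Lemma \ref{lemclose} and \eqref{exps}.

\smallskip
{\bf $\bullet$ Case $J=\{y'\}$.} Write $e_I(x,y')=\one_G(x,y')\one_I(t_k(x,y'))$. Then
$$W_J^\theta=\int\sum_Ie_I\,m_x^\theta(I)\,d\mu(x),\qquad W_J=\int\sum_Ie_I\,m_x(I)\,d\mu(x).$$
By the Cauchy--Schwarz inequality, with $0/0=0$,
$$(W_J^\theta)^2\le W_J\int\sum_Ie_I\,\frac{m_x^\theta(I)^2}{m_x(I)}\,d\mu(x).$$
Now $W_J\le\Lambda\rho^{2\beta-\gamma}$ and $\int e_I\,d\nu(y')=m_x(I)$. Integrating in $y'$ and summing over $\theta$, we get again $Q_J\le\Lambda\rho^{2\beta-\gamma}L_k(G)$.

\smallskip
{\bf $\bullet$ The other cases.} By \eqref{tubes} and the bound on $m_x(I)$,
\begin{gather*}
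W^\theta_{\{y\}}\la\Lambda\rho^{b+\beta-\gamma/2},\qquad W^\theta_{\{x,y\}}\le2\Lambda\rho^{\beta-\gamma/2},\\
W^\theta_{\{x,y'\}}\la\rho^b,\qquad W^\theta_{\{y,y'\}}\la\rho^b,\qquad W^\theta\le2.
\end{gather*}
Since $b>\beta+2\gamma$, in each of these five cases $\rho^{b(\#J-1)}W_J^\theta\la\Lambda\rho^{2\beta+\gamma}$. Then \eqref{supbound2} gives \eqref{Qpinned}.

\smallskip
By Lemmas \ref{lemclose} and \ref{lemfar}, after one deletion
$$P_k(G)\le(1+3k^{-2})\Lambda\rho_{k-1}^{2\beta-2}+C\rho^3+e^{Ck}\Lambda\rho^{2\beta-2+\gamma/2}.$$
As $\beta\le1$, this is at most $(1+4k^{-2})\Lambda\rho^{2\beta-2}$.
\end{proof}

We also apply the starred versions of Lemmas \ref{lemslab}, \ref{lemclose} and \ref{lempinned}. In cases (ii) and (iii), the step ends here. In case (i) we have $\beta<1$, so $P_k$ is not yet bounded. The unpinned energy involves one more variable, and this leaves enough room to reach the endpoint.

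\begin{lemma}\label{lemunpinned}
In case {\rm(i)}, after one deletion of type {\rm(D3)} which removes measure at most $\rho^{1/2}$, and one deletion of type {\rm(D1)}, one has $U_k(G)\le(1+4k^{-2})\Lambda$.
\end{lemma}

\begin{proof}
Here the variables are $x,y,x',y'$. Put $m=\int m_x\,d\mu$ and $m^\theta=\int m_x^\theta\,d\mu$. By \eqref{exps2} we have $\alpha,b>1-\gamma_1$ and $s>1+3\gamma_1$. So \eqref{mx}, Lemma \ref{lemclose} and their starred versions give
\begin{gather}
\|m_x\|^2,\ \|m_y^*\|^2,\ \|m\|^2\le\Lambda\rho^{2-\gamma_1},\label{un1}\\
L_k(G),\ L_k^*(G),\ \sum_\theta\|m^\theta\|^2\la\Lambda\rho^{2+2\gamma_1}.\label{un2}
\end{gather}
By \eqref{un1}, at most $\rho^{-2/3-\gamma_1}\le\rho^{-b}$ intervals satisfy $m(I)>\Lambda\rho^{4/3}$, and their total mass is at most $\rho^{2/3-\gamma_1}\le\rho^{1/2}$. We delete them by (D3). Now $m(I)\le\Lambda\rho^{4/3}$ for all $I$, and $\int W=\|m\|^2\le\Lambda\rho^{2-\gamma_1}$. We claim that $Q_J\la\Lambda^2\rho^{4+\gamma_1}$ for every $J$.

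\smallskip
{\bf $\bullet$ Case $\#J=1$.} For $J=\{x\}$, $W^\theta_J$ is the scalar product of $m_x^\theta$ and $m$. For $J=\{x'\}$, it is the scalar product of $m^\theta$ and $m_{x'}$. The cases $\{y\}$ and $\{y'\}$ are the starred versions of these. The claim follows from the Cauchy--Schwarz inequality, \eqref{un1} and \eqref{un2}.

\smallskip
{\bf $\bullet$ Case $\#J=2$.} If $J$ is $\{x,y\}$ or $\{x',y'\}$, then $W_J\le2\max_Im(I)\le2\Lambda\rho^{4/3}$. Otherwise $W_J$ is the scalar product of two vectors of the form $m_x$ or $m_y^*$, and the same bound follows from \eqref{un1}. By \eqref{supbound2},
$$Q_J\le C\Lambda^2\rho^{b+4/3+2-\gamma_1}\le C\Lambda^2\rho^{4+1/3-2\gamma_1}.$$

{\bf $\bullet$ Case $\#J\ge3$.} If $\#J=3$, then $W_J$ is at most twice a coordinate of some $m_x$ or $m^*_y$, so $W_J\le2\Lambda\rho^{1-\gamma_1/2}$. If $\#J=4$, then $W_J\le2$. In both cases \eqref{supbound2} gives $Q_J\le C\Lambda^2\rho^{5-4\gamma_1}$.

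\smallskip
Since $\gamma_1<1/10$, the claim is proved. By Lemma \ref{lemfar}, after one deletion
$$U_k(G)\le(1+3k^{-2})\Lambda+C\rho^3+e^{Ck}\Lambda\rho^{\gamma_1/2}\le(1+4k^{-2})\Lambda.\qedhere$$
\end{proof}

Let $G_k$ be the set obtained at the end. We made at most eight deletions of generation $k$, so $G_k$ is $k$-simple. It satisfies \eqref{hyp} with $k+1$ in place of $k$ and $(1+4k^{-2})\Lambda$ in place of $\Lambda$. By \eqref{cost},
\begin{equation}\label{loss}
(\mu\times\nu)\big(\Gamma\cap(G_{k-1}\setminus G_k)\big)\le CC_\epsilon\rho_k^{\sigma-b}+C\rho_k^\gamma+\rho_k^{1/2}.
\end{equation}

\subsection{End of the proof of Proposition \ref{propmain}}

Fix $\epsilon>0$ and the corresponding set $\Gamma$. Take $k_0$ so large that Section \ref{secstep} applies and that the sum over $k>k_0$ of the right-hand sides of \eqref{loss} is at most $\epsilon$. The set $G_{k_0}=X\times Y$ satisfies \eqref{hyp} for $k=k_0+1$ and $\Lambda=\rho_{k_0}^{-3}$, since $K_{k_0}\le\rho_{k_0}^{-3}$. Iterating the step, we get a set $G=\bigcap_kG_k$ with $(\mu\times\nu)(G)\ge1-2\epsilon$. As $\prod_k(1+4k^{-2})$ converges, there is a finite $\Lambda'$ such that for all $k\ge k_0$,
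$$P_k(G)\le\Lambda'\rho_k^{2\beta-2},\qquad\text{and in case (i),}\qquad U_k(G)\le\Lambda'.$$

Let $\nu_x^G$ be the image under $y\mapsto N(x-y)$ of the restriction of $\nu$ to $\{y:(x,y)\in G\}$. The measures $f_{k,x}(t)\,dt$ of \eqref{fjx} converge weakly to $\nu_x^G$ as $k\to\infty$.

In case (i), $U_k(G)=\|\int f_{k,x}\,d\mu(x)\|_2^2$ is bounded. Hence $\int\nu_x^G\,d\mu(x)$ has a density in $L^2$. This measure is the image under $(x,y)\mapsto N(x-y)$ of the restriction of $\mu\times\nu$ to $G$.

In case (iii), $\beta=1$. By Fatou's lemma, $\liminf_k\|f_{k,x}\|_2<\infty$ for $\mu$-almost every $x$. For these $x$, $\nu_x^G$ has a density in $L^2$.

In case (ii), we use that $|t_k(x,y)-N(x-y)|\le\rho_k^2/4$ for large $k$. Lemma \ref{lemcompare}(b) then gives
$$\int(\nu_x^G\times\nu_x^G)\{(t,t'):|t-t'|\le\rho_k^2/2\}\,d\mu(x)\le C\Lambda'\rho_k^{2\beta}.$$
Since $\rho_k\la\rho_{k+1}$, it follows that $\iiint|t-t'|^{-\beta'}d\nu_x^G(t)\,d\nu_x^G(t')\,d\mu(x)<\infty$ for all $\beta'<\beta$. So for $\mu$-almost every $x$, $\nu_x^G$ vanishes on all Borel sets of dimension less than $\beta$.

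Finally let $\epsilon$ run through a sequence tending to $0$. The corresponding sets $G$ cover $X\times Y$ up to a null set, and the three conclusions follow. This proves Proposition \ref{propmain}, and with it Theorem \ref{thmeas}. \qed

\section{Proof of Theorem \ref{thsets}}\label{secsets}

Fix a norm satisfying Theorem \ref{thmeas}. We may assume that $\dim_HE>0$. Let $0<s<\dim_HE$. By Frostman's lemma \cite[Theorem 8.8]{Mat95}, a compact subset of $E$ carries a probability measure $\mu$ with $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$. Then $\ldim(\mu)\ge s$, and $\mu_x$ is carried by a compact subset of $\Delta_x(E)$.

If $\dim_HE>1$, take $s>1$, and take $s>2$ if $\dim_HE>2$. Then $\mu$ vanishes on lines, and Theorem \ref{thmeas} gives (i), (iii) and the second assertion of (ii).

Suppose that $\dim_HE\le1$. If $\mu$ vanishes on lines, Theorem \ref{thmeas}(ii) gives $x\in E$ with $\dim_H\Delta_x(E)\ge s$. Otherwise $\mu(\ell)>0$ for some line $\ell$. Pick $x\in E\cap\ell$. One of the two half-lines of $\ell$ starting at $x$ meets $E$ in a set of dimension at least $s$, and $y\mapsto N(x-y)$ is a similarity on this half-line. So again $\dim_H\Delta_x(E)\ge s$. Letting $s$ tend to $\dim_HE$ proves (ii). \qed

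\section{Proof of Theorems \ref{thann} and \ref{thdyn}}\label{secann}

\subsection{Annuli with a large common part}

Here a union bound over configurations of bounded size is enough. We combine it with the counting argument of K\H ov\'ari, S\'os and Tur\'an for complete bipartite graphs.

\begin{lemma}\label{lembip}
Almost surely, for every $\kappa\in(0,1/4)$ there are $C,c>0$ with the following property. If $0<w<1$, if $\lambda$ is a Borel measure of mass at most $1$ on $B(0,4)$, and if $R:\R^d\to[1/4,2]$ is Borel, then
$$(\lambda\times\lambda)\{(x,y):|N(x-y)-R(x)|\le w\}\le C\Big(\sup_y\lambda(B(y,w^\kappa))\Big)^c.$$
\end{lemma}

\begin{proof}
It suffices to treat rational $\kappa$ and small $w$. Put $w_k=\rho_{k-1}^{1/(2\kappa)}$. Since $1/(2\kappa)>2$, we have $w_k/a_k\le\rho_k^{c}$ for large $k$. Fix an integer $m$. Call \emph{configuration of generation $k$} a family of points $x_1,\dots,x_m,y_1,\dots,y_m\in B(0,4)$ and numbers $R_1,\dots,R_m\in[1/4,2]$ such that $|N(x_i-y_j)-R_i|\le w_k$ for all $i,j$, and such that the $m^2$ lines $\R(x_i-y_j)$ make pairwise angles at least $10\rho_k$.

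Round all these data to a grid of mesh $w_k$. The conditions persist with $Cw_k$ and $9\rho_k$, and there are at most $\rho_k^{-Cm}$ possible rounded families. Fix one which satisfies the angle condition and has $|x_i-y_j|\ge c$ for all $i,j$. For each $(i,j)$ choose $\theta\in\Theta_k$ central for $x_i-y_j$. The variable $\xi_{k,\theta}$ enters $N(x_i-y_j)$ linearly, with a coefficient at least $ca_k$, and it does not affect the other $m^2-1$ distances. So the $m^2$ inequalities hold with probability at most $(Cw_k/a_k)^{m^2}$. If $m$ is large in terms of $\kappa$, the Borel--Cantelli lemma shows that almost surely there is no configuration of large generation.

Given a small $w$, choose $k$ with $\rho_k\le w^{2\kappa}<\rho_{k-1}$, so that $w<w_k$. Let $\mathcal A$ be the set of pairs in the statement and let $t=\sup_y\lambda(B(y,w^\kappa))$. By two applications of H\"older's inequality, the families $(x_i,y_j)$ with $(x_i,y_j)\in\mathcal A$ for all $i,j$ have $\lambda^{2m}$-measure at least $(\lambda\times\lambda)(\mathcal A)^{m^2}$. In such a family there are $(i,j)\ne(i',j')$ for which $\R(x_i-y_j)$ and $\R(x_{i'}-y_{j'})$ make an angle less than $10\rho_k$.

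If $j\ne j'$, the other points determine the direction of $x_{i'}-y_{j'}$ up to sign and up to $10\rho_k$, and they determine its norm up to $w$. So they confine $y_{j'}$ to two balls of radius $C\rho_k$. If $j=j'$, then $x_{i'}$ is within $C\rho_k$ of the line through $x_i$ and $y_j$. Either $|x_i-x_{i'}|\le\sqrt{\rho_k}$, or the lines $\R(x_i-y_j)$ and $\R(x_i-x_{i'})$ make an angle at most $C\sqrt{\rho_k}$. In the latter case $x_i$ and $x_{i'}$ confine $y_j$ to two balls of radius $C\sqrt{\rho_k}$.

In every case, one point is confined by the others to a set of mass at most $Ct$, because $\sqrt{\rho_k}\le w^\kappa$. Therefore $(\lambda\times\lambda)(\mathcal A)^{m^2}\le Cm^4t$.
\end{proof}

\subsection{Proof of Theorem \ref{thann}}

Fix a norm satisfying Lemma \ref{lembip}. Let $\mu$ be a Borel probability measure, let $0<\alpha\le\beta$ and $r_0>0$, and put
$$D=\{x:r^\beta\le\mu(B(x,r))\le r^\alpha\text{ for all }0<r\le r_0\}.$$
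We show that if $\delta>1+4(\beta-\alpha)/\alpha$, then
\begin{equation}\label{ratio}
\lim_{r\to0}\frac{\mu(A(x,r,\delta))}{\mu(B(x,r))}=0\quad\text{for $\mu$-almost every }x\in D.
\end{equation}
Theorem \ref{thann} follows by taking $\alpha<\ldim(\mu)$ and $\beta>\udim(\mu)$ close to these dimensions, and letting $r_0\to0$.

As in \cite{BS}, the density theorem lets us replace $A(x,r,\delta)$ with its intersection with $D$. (The density theorem holds for the balls of any norm, see \cite[2.8.9, 2.8.18 and 2.9.11]{Fed}.) Choose $\kappa<1/4$ with $\kappa\alpha(\delta-1)>\beta-\alpha$, and fix $\eta>0$.

For a large integer $n$, put $w=2^{-n(\delta-1)}$ and tile $\R^d$ with cubes $Q$ of $N$-diameter $2^{-n-1}$. Let $Q^*=\bigcup_{x\in Q}B(x,2^{-n})$. These sets have bounded overlap. Suppose that $x\in D\cap Q$, that $2^{-n-1}<r\le2^{-n}$ and that $\mu(D\cap A(x,r,\delta))\ge\eta\mu(B(x,r))$. Since $Q\subset B(x,r)\subset Q^*$, some multiple $R\in[1/4,2]$ of $w$ satisfies
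\begin{equation}\label{badx}
\mu\{y\in D\cap Q^*:|2^nN(x-y)-R|\le2w\}\ge\eta\mu(Q).
\end{equation}
Let $Z_n$ be the Borel set of $x\in D$ for which \eqref{badx} holds with some such $R$, where $Q$ is the cube containing $x$. Let $R(x)$ be the least admissible value.

The cubes with $\mu(Q)\le n^{-2}\mu(Q^*)$ have total mass at most $Cn^{-2}$. Let $Q$ be any other cube meeting $D$, so that $\mu(Q^*)\ge2^{-n\beta}$. Restrict $\mu/\mu(Q^*)$ to $D\cap Q^*$, move the centre of $Q$ to $0$ and dilate by $2^n$. The resulting measure $\lambda$ satisfies
$$\sup_y\lambda(B(y,(2w)^\kappa))\le C(2^{-n}w^\kappa)^\alpha2^{n\beta}\le C2^{-cn}.$$
By \eqref{badx} and Lemma \ref{lembip},
$$\frac{\mu(Z_n\cap Q)}{\mu(Q^*)}\cdot\frac\eta{n^2}\le C2^{-cn}.$$
Summing over $Q$ gives $\mu(Z_n)\le Cn^{-2}+C\eta^{-1}n^22^{-cn}$. By the Borel--Cantelli lemma, almost every $x$ belongs to finitely many $Z_n$. As $\eta$ is arbitrary, \eqref{ratio} follows. \qed

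\subsection{Proof of Theorem \ref{thdyn}}

By \cite[Theorem B]{PUZ}, the conclusion holds for a weakly Markov system provided that, for almost every $x$, there is a constant $\delta'$ such that
$$\mu(U_{r+r^{\delta'}}\setminus U_r)/\mu(U_r)\to0\quad\text{as }r\to0.$$
The local dimensions are positive and finite, so almost every $x$ lies in one of the sets $D$ above with $\alpha,\beta,r_0$ rational. Hence \eqref{ratio} holds at $x$ for some $\delta$. Take $\delta'=\delta+1$ and $r'=r+r^{\delta'}$. For small $r$ we have $U_{r'}\setminus U_r\subset A(x,r',\delta)$ and $B(x,r')\setminus A(x,r',\delta)\subset U_r$. The required limit thus follows from \eqref{ratio}. \qed

\end{document}
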